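\documentclass[12pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\cc}{\mathbb C}
\newcommand{\disc}{\mathbb D}
\newcommand{\circl}{\mathbb T}
\newcommand{\PP}{\mathcal P}

\title{Closed sets of Pisot--Vijayaraghavan tuples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Salem's theorem that the Pisot numbers form a closed set to Cantor's Pisot--Vijayaraghavan $k$-tuples, for every $k$. More generally, consider the integer polynomials with a fixed leading coefficient that have exactly $k$ roots outside the unit circle and none on it. We prove that the $k$-tuples of these roots form a closed subset of $\cc^k$, and that each bounded region meets only finitely many of its successive derived sets.
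\end{abstract}

\maketitle

\section{Introduction}

A \emph{Pisot number} is a real algebraic integer $\theta>1$ whose other conjugates lie in the open unit disc. In 1944, Salem \cite{Salem} proved that the set of Pisot numbers is closed. Dufresnoy--Pisot \cite{DP} then showed that the least element of its $j$th derived set tends to infinity with $j$, and Boyd--Mauldin \cite{BM} determined its order type.

One may ask what remains of this when several conjugates are allowed outside the unit circle. Kelly \cite{Kelly} obtained the analogue of Salem's theorem for a pair of complex conjugates. The general notion is due to Cantor \cite{Cantor62}: distinct algebraic integers $\theta_1,\dots,\theta_k$ of absolute value greater than $1$ form a \emph{Pisot--Vijayaraghavan $k$-tuple}, or \emph{PV $k$-tuple}, if all their conjugates other than $\theta_1,\dots,\theta_k$ lie in the open unit disc. Cantor and, later, Garth \cite{Garth} obtained partial results on limits of such tuples; see also \cite{BDGPS} for an account of the generalizations of Pisot numbers. As far as we know, the problem of whether Salem's theorem holds for PV $k$-tuples has remained open for $k\geq 2$. We show that it does.

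\begin{thm}\label{thm:PV}
Suppose that a sequence of PV $k$-tuples converges to $(\theta_1,\dots,\theta_k)\in\cc^k$. Then the distinct numbers among $\theta_1,\dots,\theta_k$ form a PV tuple. In particular, if $\theta_1,\dots,\theta_k$ are distinct, then they form a PV $k$-tuple.
\end{thm}

Coordinates can indeed merge in the limit (Example \ref{eg:sharp}), so it is better to count roots with multiplicity. For positive integers $q$ and $k$, let $\PP(q,k)$ be the set of polynomials in $\zz[t]$ that have leading coefficient $q$, no root on the unit circle, and exactly $k$ roots outside it. These polynomials need not be irreducible or primitive. Let $S(q,k)\subseteq\cc^k$ consist of the tuples of these $k$ roots, listed in any order. Theorem \ref{thm:PV} follows from the case $q=1$ of our main result.

\begin{thm}\label{thm:main}
For all positive integers $q$ and $k$, the set $S(q,k)$ is closed in $\cc^k$.
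\end{thm}

For $k=1$ and $q>1$, Pisot \cite{Pisot} proved that certain subsets of $S(q,1)$, defined by an additional condition, are closed. No such condition is needed here. Note also that we do not assume that the limit stays away from the unit circle. This is part of the conclusion, and it gives a lower bound for \emph{each} of the $k$ roots (Corollary \ref{cor:gap}).

To see where the difficulty lies, write $P^*(t)=t^{\deg P}P(1/t)$. Given a sequence of polynomials $P_n$, the classical method passes to a limit of the functions $P_n/P_n^*$, shows that the limit is a rational function, and reads off the limiting roots from its poles. For Pisot numbers the only pole in the unit disc survives in the limit. When there are several poles, some of them may be cancelled by zeros. For example, by Rouch\'e's theorem the polynomials
\[
P_n=t^n(t-2)(t-3)+2t-1
\]
lie in $\PP(1,2)$, and their two large roots tend to $2$ and $3$. However, $P_n/P_n^*$ tends to $1/(3t-1)$ near the origin, and this function carries no information about the root $2$.

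We therefore work with suitable multiples of $P_n^*$ instead. A determinant argument in Section \ref{sec:short} shows that $P_n/P_n^*$ is a quotient of two integer polynomials of bounded length. In Section \ref{sec:several} we combine this with a theorem of Bombieri--Zannier: along a subsequence, and up to cyclotomic factors, the $P_n^*$ are specializations of one polynomial $F$ in several variables. These specializations converge in the unit disc to an integer polynomial $A$. It remains to exclude two possibilities, namely that $A$ has a zero on the unit circle, so that a Salem number could occur in the limit, and that zeros of $P_n^*$ escape from the disc to the circle. In Section \ref{sec:zeros} we show that the bound on the number of roots forces $F$ and $A$ to have the same Mahler measure, and that this equality rules out both.

The theorem of Dufresnoy--Pisot extends as well, by a descent on lengths.

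\begin{thm}\label{thm:derived}
For every $j\geq 1$, the $j$th derived set of $S(q,k)$ is non-empty. Each bounded subset of $\cc^k$ meets only finitely many of these derived sets.
\end{thm}

The absence of roots on the unit circle is essential for our method. In particular, we prove nothing about limits of Salem numbers. We return to this in Subsection \ref{sec:ques}.

\section{Relations of bounded length}\label{sec:short}

Throughout, $\disc$ is the open unit disc and $\circl$ is the unit circle. Zeros are counted with multiplicity, and integrals over tori are taken with respect to the Haar probability measure. The \emph{length} $L(F)$ of a Laurent polynomial $F$ is the sum of the absolute values of its coefficients. For non-zero $F$ in $r$ variables, we put $m(F)=\int_{\circl^r}\log|F|$, and $M(F)=e^{m(F)}$ is the \emph{Mahler measure} of $F$. For $G\in\cc[t]$ with $G(0)\neq0$, Jensen's formula reads
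\begin{equation}\label{eq:jensen}
m(G)=\log|G(0)|+\sum_{\xi\in\disc,\ G(\xi)=0}\log\frac1{|\xi|}.
\end{equation}
If $P\in\PP(q,k)$ has the roots $\theta_1,\dots,\theta_k$ outside $\circl$, then $P^*(0)=q$, the zeros of $P^*$ in $\disc$ are $1/\theta_1,\dots,1/\theta_k$, and $M(P)=q|\theta_1\cdots\theta_k|$.

In this section we compare a non-zero integer determinant with the bound given by Hadamard's inequality, as in the classical rationality criteria for integral power series (see \cite{Cantor63}). The Hankel determinants used there are replaced by determinants adapted to the given polynomial.

Let $V\subseteq\qq[t]$ be a $\qq$-subspace of finite dimension $s\geq1$. By Gaussian elimination, the orders of vanishing at $0$ of the non-zero elements of $V$ take exactly $s$ values $\nu_1<\dots<\nu_s$. For $g_1,\dots,g_s\in\cc[[t]]$, let $\Delta_V(g_1,\dots,g_s)$ be the determinant of the matrix whose $(i,j)$ entry is the coefficient of $t^{\nu_i}$ in $g_j$.

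\begin{lem}\label{lem:det}
Let $g_1,\dots,g_s\in V$. Then $\Delta_V(g_1,\dots,g_s)\neq0$ if and only if $g_1,\dots,g_s$ is a basis of $V$. Moreover, for each $W\in\cc[[t]]$ with $W(0)\neq0$,
\[
\Delta_V(g_1,\dots,g_s)=W(0)^s\,\Delta_V(g_1/W,\dots,g_s/W).
\]
\end{lem}

\begin{proof}
Both sides of the identity are alternating and $\qq$-multilinear on $V^s$. Hence it suffices to show that they are equal and non-zero on one basis. Choose a basis in which $g_j$ has order $\nu_j$. Then both matrices are triangular. Their diagonal entries are the lowest non-zero coefficients of the $g_j$, respectively the same numbers divided by $W(0)$.
\end{proof}

The next proof splits a sequence into a few large terms, a part of small total mass, and a uniformly tiny remainder. This device is familiar from regularity lemmas in additive combinatorics, see e.g.~\cite{Green}.

\begin{lem}\label{lem:set}
For each $\varepsilon>0$ there is an integer $N(\varepsilon)$ with the following property. Let $w\colon\zz\to[0,\infty)$ vanish on the negative integers and have sum at most $2$. Then there is a non-empty set $E$ of non-negative integers with $|E|\leq N(\varepsilon)$ such that
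\[
\rho(\nu)=\sum_{e\in E}w(\nu-e)
\]
exceeds $\varepsilon$ for at most $\frac32|E|$ integers $\nu$.
\end{lem}

\begin{proof}
Choose distinct non-negative integers $x_1,x_2,\dots$ that include the support of $w$ and satisfy $w(x_1)\geq w(x_2)\geq\cdots$. Then $w(x_l)\leq2/l$.

For $r\geq1$, let $X_r=\{x_1,\dots,x_r\}$ and let $jX_r$ be its $j$-fold sumset, with $0X_r=\{0\}$. Let $J$ be the least positive integer with $(5/4)^J>(J+1)^r$, and put $N_r=J^r$. Since $|jX_r|\leq(j+1)^r$, there is some $0\leq j<J$ with $|(j+1)X_r|\leq\frac54|jX_r|$. Thus the set $E_r=jX_r$ satisfies
\[
|E_r|\leq N_r,\qquad |E_r+X_r|\leq\tfrac54|E_r|.
\]

Define $r_0=1$ and $r_{i+1}=r_i+\lceil4N_{r_i}/\varepsilon\rceil$. These numbers depend only on $\varepsilon$. The sets $X_{r_{i+1}}\setminus X_{r_i}$ are pairwise disjoint, so for some $0\leq i<\lceil16/\varepsilon\rceil$ the sum of $w$ over $Y=X_{r_{i+1}}\setminus X_{r_i}$ is at most $\varepsilon/8$. We take $E=E_{r_i}$, whose size is bounded in terms of $\varepsilon$.

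Let $\rho'(\nu)$ be the sum of those terms of $\rho(\nu)$ for which $\nu-e\in Y$. Then $\sum_\nu\rho'(\nu)\leq\varepsilon|E|/8$, so $\rho'(\nu)>\varepsilon/2$ for at most $|E|/4$ integers $\nu$. For $\nu\notin E+X_{r_i}$ we have
\[
\rho(\nu)\leq\rho'(\nu)+|E|\cdot\frac2{r_{i+1}}\leq\rho'(\nu)+\frac\varepsilon2.
\]
Hence $\rho(\nu)>\varepsilon$ for at most $\frac54|E|+\frac14|E|$ integers $\nu$.
\end{proof}

\begin{prop}\label{prop:short}
For each $H\geq1$ there is a constant $c(H)$ with the following property. If $P\in\zz[t]$ has no root on $\circl$ and $M(P)\leq H$, then there are non-zero $\alpha,\beta\in\zz[t]$ with
\[
\alpha P^*=\beta P,\qquad L(\alpha)+L(\beta)\leq c(H).
\]
\end{prop}

\begin{proof}
Write $P=a\prod(t-\theta)$ and put
\[
W=a\prod_{|\theta|>1}(t-\theta)\prod_{|\theta|<1}(1-\bar\theta t).
\]
Then $W$ has no zero in the closed unit disc, $|W(0)|=M(P)\leq H$, and $|W|=|P|=|P^*|$ on $\circl$. By Parseval's identity, the expansions $P/W=\sum u_jt^j$ and $P^*/W=\sum v_jt^j$ satisfy $\sum|u_j|^2=\sum|v_j|^2=1$. Apply Lemma \ref{lem:set} to $w(j)=|u_j|^2+|v_j|^2$ with $\varepsilon=H^{-8}/9$, and write $N=N(\varepsilon)$. Let $V$ be the $\qq$-span of the $2|E|$ polynomials
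\begin{equation}\label{eq:family}
t^eP,\quad t^eP^*\qquad(e\in E).
\end{equation}

Suppose that these polynomials are linearly independent. Then their determinant $\Delta_V$ is a non-zero integer. By Lemma \ref{lem:det}, after dividing all of them by $W$ we obtain a determinant of absolute value at least $H^{-2|E|}$. Its $i$th row has squared Euclidean norm $\rho(\nu_i)\leq2$, and at least $|E|/2$ of its $2|E|$ rows have $\rho(\nu_i)\leq\varepsilon$. Hadamard's inequality gives
\[
H^{-4|E|}\leq2^{2|E|}(\varepsilon/2)^{|E|/2}=(8\varepsilon)^{|E|/2}.
\]
This says that $H^{-8}\leq8\varepsilon$, contrary to the choice of $\varepsilon$.

Therefore $s=\dim V<2|E|$. Choose a basis $g_1,\dots,g_s$ of $V$ from the list \eqref{eq:family}, let $g_0$ be a further entry of the list, and put
\[
c_i=(-1)^i\Delta_V(g_0,\dots,g_{i-1},g_{i+1},\dots,g_s)\in\zz\qquad(0\leq i\leq s).
\]
Then $c_0\neq0$. For each $j$, the coefficient of $t^{\nu_j}$ in $\sum c_ig_i\in V$ is a determinant with two equal rows, and so it vanishes. By the definition of the $\nu_j$, it follows that $\sum c_ig_i=0$.

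The coefficient sequence of each $g_j/W$ has Euclidean norm $1$. Lemma \ref{lem:det} and Hadamard's inequality, now applied to the columns, give $|c_i|\leq H^s$. Collecting the multiples of $P$ and of $P^*$, we obtain $\alpha P^*=\beta P$ with $L(\alpha)+L(\beta)\leq2NH^{2N}$. Since $c_0\neq0$, one of $\alpha,\beta$ is non-zero, and hence both are.
\end{proof}

\section{Polynomials in several variables}\label{sec:several}

Let $d\geq0$. We call a sequence of vectors $a_n\in\zz^d$ \emph{generic} if, for every non-zero $\gamma\in\zz^d$, the scalar product $\gamma\cdot a_n$ tends either to $+\infty$ or to $-\infty$. In the first case we write $\gamma\succ0$. This makes $\zz^d$ a totally ordered group. For a Laurent polynomial $F$ in $t$ and $z=(z_1,\dots,z_d)$, we write
\[
F_n(t)=F(t,t^{a_n}),\qquad\text{where }t^{a_n}=(t^{a_{n,1}},\dots,t^{a_{n,d}}).
\]
A fixed non-zero vector of $\zz^{d+1}$ is orthogonal to $(1,a_n)$ for only finitely many $n$. In particular, for large $n$ distinct monomials of $F$ give distinct monomials of $F_n$, so $F$ and $F_n$ have the same non-zero coefficients.

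We need two known results on such specializations. The first was conjectured by Schinzel.

\begin{thm}[{Bombieri--Zannier \cite[Appendix]{Schinzel}; see also \cite{BMZ}}]\label{thm:BZ}
Let $U,V\in\qq[y_1^{\pm1},\dots,y_r^{\pm1}]$ be coprime. There is a constant $c$ with the following property. If $b\in\zz^r$, and if $\xi\in\cc^\times$ is not a root of unity and satisfies
\[
U(\xi^{b_1},\dots,\xi^{b_r})=V(\xi^{b_1},\dots,\xi^{b_r})=0,
\]
then $\gamma\cdot b=0$ for some $\gamma\in\zz^r$ with $0<\max_i|\gamma_i|\leq c$.
\end{thm}

\begin{thm}[{Boyd \cite{Boyd81}, Lawton \cite{Lawton}; see also \cite[Theorem 1.1]{BGMP}}]\label{thm:Lawton}
Let $F\in\cc[y_1^{\pm1},\dots,y_r^{\pm1}]$ be non-zero. Let $b_n\in\zz^r$ be vectors such that each non-zero vector of $\zz^r$ is orthogonal to $b_n$ for only finitely many $n$. Then $m(F(t^{b_n}))\to m(F)$.
\end{thm}

The use of Theorem \ref{thm:BZ} to control a greatest common divisor in the next proof follows Filaseta--Granville--Schinzel \cite{FGS}. A similar reduction to generic exponents appears in \cite{Smyth}.

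\begin{prop}\label{prop:model}
Let $P_n\in\PP(q,k)$ be a sequence with bounded Mahler measure. After passing to a subsequence, there are a generic sequence $a_n\in\zz^d$ and a Laurent polynomial
\begin{equation}\label{eq:model}
F(t,z)=A(t)+\sum_{\gamma\succ0}B_\gamma(t)z^\gamma,\qquad A\in\zz[t],\quad A(0)\neq0,\quad B_\gamma\in\zz[t^{\pm1}],
\end{equation}
such that
\begin{enumerate}
\item $F_n=\pm C_nP_n^*$, where $C_n$ is a (possibly empty) product of cyclotomic polynomials,
\item no point of $\circl$ is a common zero of $A$ and all the $B_\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We pass to subsequences freely. Dividing $P_n$ by a power of $t$ does not change $P_n^*$, so we may assume that $P_n(0)\neq0$.

Let $g_n$ be a greatest common divisor of $P_n$ and $P_n^*$ in $\zz[t]$. Then $g_n^*=\pm g_n$, and $g_n$ has no root on $\circl$ and at most $k$ roots outside it. Hence $\deg g_n\leq2k$. Also $M(g_n)\leq M(P_n)$. There are only finitely many integer polynomials of bounded degree and bounded measure, so we may assume that $g_n=g$ is constant. Put $R_n=P_n/g$. The polynomials $R_n$ and $R_n^*=\pm P_n^*/g$ are coprime in $\zz[t]$, and $M(R_n)\leq M(P_n)$.

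By Proposition \ref{prop:short}, we have $\alpha_nR_n^*=\beta_nR_n$ with non-zero $\alpha_n,\beta_n\in\zz[t]$ of bounded length. We may thus assume that
\[
\alpha_n=\sum_{j=1}^Ju_jt^{e_{n,j}},\qquad\beta_n=\sum_{j=1}^Jv_jt^{e_{n,j}},
\]
where $J$ and the integers $u_j,v_j$ do not depend on $n$.

Let $\varphi_n\colon\zz^{J+1}\to\zz$ be the scalar product with $(1,e_{n,1},\dots,e_{n,J})$. By a diagonal argument, we may assume that for every $\gamma\in\zz^{J+1}$ the sequence $\varphi_n(\gamma)$ is eventually constant, tends to $+\infty$, or tends to $-\infty$. The vectors for which it is eventually zero form a subgroup $\Lambda$. As $\Lambda$ is finitely generated, $\varphi_n$ factors through $\Gamma=\zz^{J+1}/\Lambda$ for large $n$. Let $\gamma_0\in\Gamma$ be the class of the first basis vector, so that $\varphi_n(\gamma_0)=1$. The classes on which $\varphi_n$ is eventually constant are exactly the multiples of $\gamma_0$. Hence $\Gamma/\zz\gamma_0$ is torsion-free, and we may write $\Gamma=\zz\gamma_0\oplus\zz^d$. The restrictions of the $\varphi_n$ to $\zz^d$ are then given by a generic sequence $a_n$.

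Expressing the remaining basis vectors in this decomposition, we obtain non-zero $U,V\in\zz[t^{\pm1},z^{\pm1}]$ with $U_n=\alpha_n$ and $V_n=\beta_n$. Divide $U$ and $V$ by their greatest common divisor in this unique factorization domain. They are now coprime, and still $U_nR_n^*=V_nR_n$. Since $R_n$ and $R_n^*$ are coprime, there is $D_n\in\zz[t^{\pm1}]$ with
\[
U_n=D_nR_n,\qquad V_n=D_nR_n^*.
\]
For large $n$, the content of $D_n$ divides all the coefficients of $U$ and $V$, and so it equals $1$. By Theorem \ref{thm:BZ} with $b=(1,a_n)$, for large $n$ every zero of $D_n$ in $\cc^\times$ is a root of unity. Thus, up to a sign and a power of $t$, the polynomial $D_n$ is a product of cyclotomic polynomials. We have $gV_n=\pm D_nP_n^*$.

Let $h$ be the product, with multiplicities, of those irreducible factors of $gV$ that lie in $\zz[t]$ and have a root on $\circl$. None of these factors divides $P_n^*$, so $h$ divides $D_n$. Put $F=gV/h$. Multiplying $F$ by a monomial in $z$, we arrange that the least exponent of $z$ with respect to $\succ$ is $0$. Multiplying by a power of $t$, we then bring $F$ into the form \eqref{eq:model}.

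For large $n$, the specialization $F_n$ is a polynomial with constant term $A(0)\neq0$, and it equals $\pm(D_n/h)P_n^*$ up to a power of $t$. This proves (1). If $A$ and all the $B_\gamma$ vanished at some $\tau\in\circl$, then the minimal polynomial of $\tau$ over $\zz$ would divide $F$, contrary to the choice of $h$. This proves (2).
\end{proof}

\section{Zeros near the unit circle}\label{sec:zeros}

The specializations $F_n$ of a polynomial \eqref{eq:model} converge to $A$ locally uniformly in $\disc$. On its own, this says nothing about their behavior near $\circl$. A bound on the number of their zeros supplies the missing information.

\begin{prop}\label{prop:zeros}
Let $a_n\in\zz^d$ be a generic sequence and let $F$ be of the form \eqref{eq:model}. Assume that no point of $\circl$ is a common zero of $A$ and all the $B_\gamma$, and that the number of zeros of $F_n$ in $\disc$ is bounded. Then $A$ has no zero on $\circl$. Furthermore, for large $n$ the polynomials $F_n$ and $A$ have equally many zeros in $\disc$, and these zeros of $F_n$ converge to those of $A$.
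\end{prop}

\begin{proof}
We consider only $n$ so large that, whenever $B_\gamma\neq0$, we have $\gamma\cdot a_n>0$ and $B_\gamma(t)t^{\gamma\cdot a_n}\in t\zz[t]$. Then $F_n$ is a polynomial with $F_n(0)=A(0)$.

Let $\ell$ be the number of zeros of $A$ in $\disc$. By Hurwitz's theorem, $\ell$ of the zeros of $F_n$ in $\disc$ converge to those of $A$, and the absolute values of the remaining ones tend to $1$. There are boundedly many of the latter, so their contribution to \eqref{eq:jensen} tends to $0$. Hence $m(F_n)\to m(A)$. On the other hand, $m(F_n)\to m(F)$ by Theorem \ref{thm:Lawton}, and therefore
\begin{equation}\label{eq:equal}
m(F)=m(A).
\end{equation}

Now fix $n$. For $(\tau,\omega)\in\circl\times\circl^d$, consider the polynomial
\[
f_{\tau,\omega}(s)=F(\tau,\omega_1s^{a_{n,1}},\dots,\omega_ds^{a_{n,d}})=A(\tau)+\sum_{\gamma\succ0}B_\gamma(\tau)\,\omega^\gamma s^{\gamma\cdot a_n}\in\cc[s].
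\]
Its constant term is $A(\tau)$. By Fubini's theorem, the invariance of Haar measure, and \eqref{eq:equal},
\[
\int_{\circl\times\circl^d}\bigl(m(f_{\tau,\omega})-\log|A(\tau)|\bigr)=m(F)-m(A)=0.
\]
When $A(\tau)\neq0$, formula \eqref{eq:jensen} shows that the integrand is non-negative, and that it vanishes only if $f_{\tau,\omega}$ has no zero in $\disc$. Thus $f_{\tau,\omega}$ has no zero in $\disc$ for almost all $(\tau,\omega)$, and in particular for a dense set of them. Its coefficients depend continuously on $(\tau,\omega)$, so Hurwitz's theorem gives, for \emph{every} $(\tau,\omega)\in\circl\times\circl^d$,
\begin{equation}\label{eq:dichotomy}
f_{\tau,\omega}\text{ has no zero in }\disc,\quad\text{or}\quad f_{\tau,\omega}\text{ is identically zero.}
\end{equation}

Suppose that $A(\tau)=0$ for some $\tau\in\circl$. Then $f_{\tau,\omega}(0)=0$ for all $\omega\in\circl^d$, so all these polynomials are identically zero by \eqref{eq:dichotomy}. Setting $s=1$ gives $F(\tau,\omega)=0$ for all $\omega\in\circl^d$. Hence $B_\gamma(\tau)=0$ for all $\gamma$, contrary to our assumption. Therefore $A$ has no zero on $\circl$, and the first alternative in \eqref{eq:dichotomy} always holds.

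For $0\leq s\leq1$, put
\[
G_s(t)=A(t)+\sum_{\gamma\succ0}s^{\gamma\cdot a_n}B_\gamma(t)\,t^{\gamma\cdot a_n}\in\cc[t],
\]
so that $G_0=A$ and $G_1=F_n$. For $s<1$ and $\tau\in\circl$ we have $G_s(\tau)=f_{\tau,\omega}(s)\neq0$, where $\omega=\tau^{a_n}$. By the argument principle, $G_s$ has exactly $\ell$ zeros in $\disc$ for all $0\leq s<1$. Letting $s\to1$ and using Hurwitz's theorem once more, we see that $F_n$ has at most $\ell$ zeros in $\disc$. For large $n$, these are precisely the $\ell$ zeros found at the beginning of the proof.
\end{proof}

\section{Closed sets and derived sets}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta^{(n)}\in S(q,k)$ converge to $\theta=(\theta_1,\dots,\theta_k)\in\cc^k$, and let $P_n\in\PP(q,k)$ be corresponding polynomials. Then $|\theta_i|\geq1$ for all $i$, and $M(P_n)=q|\theta_1^{(n)}\cdots\theta_k^{(n)}|$ is bounded. Pass to a subsequence and take $F$ and $A$ as in Proposition \ref{prop:model}.

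Since $F_n=\pm C_nP_n^*$, we have $A(0)=\pm q$, and the zeros of $F_n$ in $\disc$ are exactly $1/\theta_1^{(n)},\dots,1/\theta_k^{(n)}$. By Proposition \ref{prop:zeros}, the polynomial $A$ has no zero on $\circl$, and it has exactly $k$ zeros in $\disc$, namely $1/\theta_1,\dots,1/\theta_k$. Hence one of $\pm A^*$ lies in $\PP(q,k)$, and its roots outside $\circl$ are $\theta_1,\dots,\theta_k$. Thus $\theta\in S(q,k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PV}]
For a PV $k$-tuple, the product of the distinct minimal polynomials of its coordinates lies in $\PP(1,k)$, so the tuple lies in $S(1,k)$. By Theorem \ref{thm:main}, there is $P\in\PP(1,k)$ whose roots outside $\circl$ are $\theta_1,\dots,\theta_k$. Each $\theta_i$ is therefore an algebraic integer with $|\theta_i|>1$. Each of its conjugates is a root of $P$, and so it either is one of $\theta_1,\dots,\theta_k$ or lies in $\disc$.
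\end{proof}

\begin{cor}\label{cor:gap}
For all $q$, $k$ and $H$ there is $\delta>0$ such that no $P\in\PP(q,k)$ with $M(P)\leq H$ has a root in the annulus $1\leq|t|<1+\delta$.
\end{cor}

\begin{proof}
The tuples in $S(q,k)$ with $q|\theta_1\cdots\theta_k|\leq H$ form a compact set by Theorem \ref{thm:main}. The continuous function $\min_i|\theta_i|$ is greater than $1$ on this set.
\end{proof}

\begin{eg}\label{eg:sharp}
By Rouch\'e's theorem, $t^n(t-3)^2-1$ lies in $\PP(1,2)$ for $n\geq1$. Its two large roots are real, lie on opposite sides of $3$, and tend to $3$. Thus a sequence of PV pairs can converge to $(3,3)$.

The polynomials $t^k-2$ and $qt-(q+1)$ show that roots can approach the unit circle as soon as either $k$ or $q$ is allowed to grow.
\end{eg}

We turn to derived sets. For $\theta\in S(q,k)$, let $\lambda(\theta)\geq1$ be the least length of a non-zero polynomial in $\zz[t]$ whose zeros in $\disc$ are exactly $1/\theta_1,\dots,1/\theta_k$. Zeros on $\circl$ are allowed here.

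\begin{lem}\label{lem:descent}
\leavevmode
\begin{enumerate}
\item The function $\lambda$ is bounded on every bounded subset of $S(q,k)$.
\item Let $\theta^{(n)}\in S(q,k)$ converge to $\theta$, with $\theta^{(n)}\neq\theta$ for all $n$. If $l$ is an integer such that $\lambda(\theta^{(n)})\leq l$ for all $n$, then $\lambda(\theta)\leq l-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise there is a bounded sequence in $S(q,k)$ along which $\lambda$ tends to infinity. Applying Proposition \ref{prop:model} to corresponding polynomials, we obtain a subsequence along which $\lambda\leq L(F_n)\leq L(F)$, a contradiction.

(2) By Theorem \ref{thm:main} we have $\theta\in S(q,k)$, and in particular all the $1/\theta_i$ lie in $\disc$. Let $G_n$ be a polynomial attaining $\lambda(\theta^{(n)})$. Then $G_n(0)\neq0$. Along a subsequence, each coefficient of $G_n$ is eventually constant. The limit $G$ is an integer polynomial with $G(0)\neq0$ and $L(G)\leq l$, and $G_n\to G$ locally uniformly in $\disc$. By Hurwitz's theorem, the zeros of $G$ in $\disc$ are exactly $1/\theta_1,\dots,1/\theta_k$.

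If $L(G)=l$, then $G_n=G$ for large $n$, so $\theta^{(n)}$ is a permutation of $\theta$. As $\theta^{(n)}\to\theta$, this forces $\theta^{(n)}=\theta$ for large $n$, which was excluded. Hence $\lambda(\theta)\leq L(G)\leq l-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:derived}]
If $\theta$ is a Pisot number with minimal polynomial $P$, then $q(t-2)^{k-1}P\in\PP(q,k)$, and so $(\theta,2,\dots,2)\in S(q,k)$. The set of Pisot numbers has non-empty derived sets of every finite order (see \cite{BM}), and hence so does $S(q,k)$.

Let $\Omega\subseteq\cc^k$ be a bounded open set. By Lemma \ref{lem:descent}(1), there is an integer $l$ with $\lambda\leq l$ on $S(q,k)\cap\Omega$. By Lemma \ref{lem:descent}(2) and induction, $\lambda\leq l-j$ at every point of the $j$th derived set that lies in $\Omega$. Since $\lambda\geq1$, there is no such point when $j\geq l$.
\end{proof}

\subsection{Questions}\label{sec:ques}
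Our proof of Corollary \ref{cor:gap} uses compactness and gives no value for $\delta$.

\begin{ques}
How does the best constant $\delta$ in Corollary \ref{cor:gap} depend on $q$, $k$ and $H$?
\end{ques}

For the minimal polynomial of a Salem number we have $P^*=P$, and a relation as in Proposition \ref{prop:short} carries no information. For $k=1$, the following question is essentially Boyd's conjecture \cite{Boyd77} that the Pisot and Salem numbers together form a closed set.

\begin{ques}
Does Theorem \ref{thm:main} remain true for $q=1$ if roots on the unit circle are allowed in the definition of $\PP(q,k)$?
\end{ques}

\end{document}
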